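\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\spe}{sp}

\title{$R$-equivalence on rationally connected varieties over bordered Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a compact Riemann surface and let $S\neq B$ be a connected compact subset. We show that every smooth projective rationally connected variety over the field of algebraic functions meromorphic near $S$ has exactly one $R$-equivalence class. In particular, on any rationally connected variety over $\CC(B)$, two rational points are joined by a rational curve whose coefficients are algebraic functions, single-valued outside an arbitrarily short arc.
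\end{abstract}

\section{Introduction}

Let $X$ be a projective variety over a field $K$ of characteristic zero. Manin's \textit{$R$-equivalence} \cite{Man} is the smallest equivalence relation $\sim$ on $X(K)$ such that $g(0)\sim g(\infty)$ for every morphism $g:\PP^1_K\to X$. In this paper a \textit{rationally connected variety} is a smooth projective geometrically integral variety on which any two geometric points lie on a rational curve.

Let $B$ be a compact connected Riemann surface. By Graber, Harris and Starr \cite{GHS}, a rationally connected variety over $\CC(B)$ has a rational point. Colliot-Th\'el\`ene asks whether all its rational points are $R$-equivalent, over this field and over other $C_1$ fields (\cite{CT}, 10.11). Pirutka \cite{Pi} proves that this holds over $\CC(B)$ and $\CC((t))$ for \textit{rationally simply connected} varieties, and for smooth complete intersections in $\PP^n$ with $\sum d_i^2\leq n+1$. She applies \cite{GHS} to a space of rational curves through two points, so that this space must itself be rationally connected.

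For arbitrary rationally connected varieties, a positive answer over $\CC(t)$ would be surprising. On a conic bundle over $\PP^1_{\CC(t)}$ it would give a horizontal rational curve, so that all complex conic bundles over $\PP^2$ would be unirational. We show that the answer is positive, with no further assumption on the variety, once an arbitrarily small part of $B$ is removed.

\begin{df}
Let $S\subset B$ be a nonempty connected compact set. We write $\OO(S)$ and $\MM(S)$ for the rings of germs of holomorphic and of meromorphic functions along $S$. We denote by $K_S$ the algebraic closure of $\CC(B)$ in $\MM(S)$.
\end{df}

Each $K_S$ is a $C_1$ field. If $S$ is a point, it is a henselization of $\CC(B)$. If $S=B$, it is $\CC(B)$. Our main result covers every case except the last one.

\begin{theo}\label{main}
Assume that $S\neq B$. Let $X$ be a rationally connected variety over $K_S$. Then
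\begin{itemize}
\item[(i)] $X(K_S)/R$ has exactly one element;
\item[(ii)] $X(\MM(S))/R$ has exactly one element.
\end{itemize}
\end{theo}

No assumption is made on the singular fibres above $S$. For function fields we obtain:

\begin{cor}\label{arc}
Let $X$ be a rationally connected variety over $\CC(B)$, for instance a smooth complete intersection in $\PP^n$ with $\sum d_i\leq n$. Let $\Gamma\subset B$ be a smooth simple arc with distinct endpoints. Then any two points of $X(\CC(B))$ are joined by a rational curve defined over a finite extension of $\CC(B)$ which consists of meromorphic functions on $B\setminus\Gamma$.
\end{cor}

We do not settle the case $S=B$, and we have no bound for the degree of the curve as $\Gamma$ shrinks.

Several neighbouring questions have recently been treated for all rationally connected varieties. For zero-cycles and one-cycles, see Tian \cite{Ti}, Tian and Xu \cite{TX} and Wu \cite{Wu}. These results allow curves of any genus. Du, Guo and Xie \cite{DGX} prove approximation theorems for sections of smooth rationally connected fibrations over open Riemann surfaces, and rationally connected manifolds are Oka by \cite{ADGWX}. These theorems produce maps from Stein manifolds, whereas an $R$-equivalence is a meromorphic map on the whole of $S\times\PP^1$.

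We never deform ruled surfaces over $B$. Instead we place two sections on the two sheets of a split double cover of $B$, and we exchange the sheets by moving the branch points, in the spirit of \cite{GHS}. Section \ref{s2} collects some tools, mostly based on Koll\'ar's work over large fields \cite{Ko99}, \cite{Ko04}. In section \ref{s3} we let the branch points tend to a singular fibre and obtain $R$-equivalence over the completions of $\CC(B)$. In section \ref{s4} we treat two sections with the same jets at the singular fibres. The theorem and the corollary are proved in sections \ref{s5} and \ref{s6}.

\section{Rational curves over large fields}\label{s2}

\subsection{Combs}

All fields have characteristic zero. A field $E$ is \textit{large} if the rational points of a smooth connected $E$-variety are Zariski dense as soon as there is one. This holds for nontrivially valued henselian fields, and for the fraction field of a domain which is complete with respect to a nonzero ideal \cite{Pop}.

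Let $X$ be rationally connected over $E$, and let $U\subset\mathrm{Hom}(\PP^1,X)$ be the open subscheme of very free curves. The morphism $ev:U\to X\times X$, $g\mapsto(g(0),g(\infty))$, is smooth. We use the following facts.
\begin{itemize}
\item[(a)] If $E$ is large, then $x\sim y$ if and only if $ev^{-1}(x,y)$ has an $E$-point (\cite{Ko04}, Thm.~23). In particular, over a complete valued field the relation is open.
\item[(b)] Let $E$ be henselian and discretely valued, of residue characteristic zero. If $x\sim y$ over a complete discretely valued extension with the same uniformizer, then $x\sim y$ over a finite unramified extension of $E$. This follows from (a) and N\'eron's smoothening process (\cite{BLR}, 3.6).
\item[(c)] On a proper scheme over a discrete valuation ring, $R$-equivalent points have $R$-equivalent specializations \cite{Ko04}.
\end{itemize}

\begin{lem}\label{comb}
Let $E$ be large and let $L$ be a finite \'etale $E$-algebra. Let $x\in X(E)$ and $y\in X(L)$ be $R$-equivalent over each factor of $L$. Then there are a morphism $g:\PP^1_E\to X$ and a closed immersion $v:\Spec L\to\Aff^1_E\setminus\{0\}$ such that
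$$g(0)=x,\qquad g(v)=y,\qquad H^1(\PP^1,g^*T_X(-0-v))=0.$$
\end{lem}

\begin{proof}
Choose a closed immersion $\theta:\Spec L\to\Aff^1\setminus\{0\}$ and blow up $\theta\times 0$ in $\PP^1\times\Aff^1_\epsilon$. The fibre $\epsilon=0$ is a comb. Send its handle to $x$. On its teeth $\PP^1_L$ use very free curves which send the node to $x$ and the limit of $\theta+\epsilon$ to $y$. The pull-back of $T_X$, twisted down by the marked points $0$ and $\theta+\epsilon$, has no $H^1$. So the scheme of maps with the prescribed values is smooth over $\Aff^1$ at this $E$-point. By largeness, every Zariski neighbourhood of it has an $E$-point with $\epsilon\neq0$.
\end{proof}

\begin{lem}\label{spray}
Let $R$ be a semi-local domain containing $\CC$. Let $\XX$ be smooth and projective over $R$, of relative dimension $n$, and let $z\in\XX(R)$. Assume that over a finite \'etale cover of $\Spec R$ there are $n$ families of free rational curves through $z$ with everywhere independent tangent vectors at $z$. Then $z$ lifts to an affine scheme $Y$, \'etale over $\XX$, carrying a family of rational curves which joins each point of $Y$ to $z$. In particular, the image of a point of $Y$ with values in a field is $R$-equivalent to $z$ over this field.
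\end{lem}

\begin{proof}
Embed the disjoint union of $n$ copies of the cover in $\mathbb G_{m,R}$. Attach the given curves at these points $\theta_j$ to a handle $\PP^1$ contracted to $z$. Smooth the nodes with independent parameters $\epsilon_j$, which range over a Weil restriction of $\Aff^1$. The scheme of maps $g$ from the curves of this family to $\XX$ with $g(0)=z$ is smooth over the parameter space at the comb.

Let $\xi_j$ be the tangent vectors of the teeth. On the handle, a first order deformation is the vector field
$$\sum_j\epsilon_j\xi_j\Big(\frac1{u-\theta_j}+\frac1{\theta_j}\Big).$$
Its value at $\infty$ is $\sum\epsilon_j\xi_j/\theta_j$. Thus $g\mapsto g(\infty)$ is smooth at the comb, and we take for $Y$ an \'etale slice.
\end{proof}

\subsection{Implicit functions}

We need the following form of Tougeron's implicit function theorem.

\begin{lem}\label{ift}
Let $R$ be a domain and let $0\neq h\in R$. Let $Z$ be an affine $R$-scheme of finite presentation and let $\sigma\in Z(R)$. Let $Y\to Z_{R[1/h]}$ be affine and \'etale, with a given lift of $\sigma$. For $N$ large enough:
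\begin{itemize}
\item[(i)] for every henselian pair $(A,I)$ over $R$, any point of $Z(A)$ congruent to $\sigma$ modulo $h^NI$ lifts to $Y(A[1/h])$;
\item[(ii)] if $Z=\Aff^n$, $\sigma=0$ and $R$ is a normed algebra, then $h^Na$ lifts to $Y$ for all small $a$ with entries in the completion of $R$. The coordinates of the lift, centred at the lift of $\sigma$, are convergent power series in $a$ with coefficients in $R$ and no constant term.
\end{itemize}
\end{lem}

\begin{proof}
Choose coordinates $z$ on $Z$ centred at $\sigma$. Define $Y$ by a square system $f(z,y)=0$ with coefficients in $R$, the given lift being $y=0$. The Jacobian matrix $J$ at the origin is invertible over $R[1/h]$. Take $k$ such that $h^kJ^{-1}$ has entries in $R$. The substitution $z=h^{2k+2}a$, $y=h^{k+1}\tau$ transforms the system into
\begin{equation}\label{normal}
\tau+h\,G(a,\tau)=0,\qquad G\in (a)+(\tau)^2,
\end{equation}
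with $G$ polynomial over $R$. This is solved by Hensel's lemma in case (i), and by iteration in case (ii).
\end{proof}

\begin{lem}\label{nash}
Assume $S\neq B$. The fields $K_S$ and $\MM(S)$ are large. For $X$ rationally connected over $K_S$, the map $X(K_S)/R\to X(\MM(S))/R$ is bijective.
\end{lem}

\begin{proof}
Let $y$ be a point of a smooth $\MM(S)$-variety and let $\pi$ be \'etale coordinates at $y$. Apply Lemma \ref{ift} (ii) to $R=\OO(S^+)$ with the supremum norm, where $S^+\neq B$ is a small compact neighbourhood of $S$. We see that $\pi(y)+h^Na$ lifts to an $\MM(S)$-point for all small $a$. By Runge's theorem, there is a Zariski dense set of such $a$ for which $\pi(y)+h^Na$ has entries in $\CC(B)$. If the variety and $\pi$ are defined over $K_S$, the corresponding lifts are $K_S$-points.

This proves largeness and, by (a), injectivity. For surjectivity, let $x\in X(\MM(S))$. Apply the same argument to $\{g\in U: g(0)=x\}$ at a point with $g(\infty)=x$, using coordinates which include \'etale $K_S$-coordinates of $g(\infty)$.
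\end{proof}

\subsection{Sections}

Let $\XX\to B$ be a regular projective model of a rationally connected variety. Its sections lie in the smooth locus, where the relative tangent bundle $\Theta$ is defined. A \textit{holomorphic family} $z_w$ is a holomorphic map over $B$ from a neighbourhood of $S\times\{0\}\subset B\times\CC^d$ to $\XX$. The smoothing of combs (\cite{KMM}, \cite{GHS}, \cite{HT}) gives the following statement, over any algebraically closed ground field.

\begin{lem}\label{sec}
Let $z$ be a section and let $Z$ be an effective divisor on $B$. Let $A$ be a finite set of points of good reduction, disjoint from $Z$. There is a section $z'$ which agrees with $z$ on $Z$, takes prescribed values on $A$, and satisfies $H^1(z'^*\Theta(-Z-A))=0$. It is obtained by smoothing a comb with handle $z$ and with teeth at $A$ and at general points.
\end{lem}

If $A\cap S=\emptyset$ and $S\neq B$, all teeth can be attached outside $S$. Then we may take $z'=z_w$, where $z_w$ is a holomorphic family with $z_0=z$ and $w$ is arbitrarily small.

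\section{$R$-equivalence over the completions}\label{s3}

\begin{prop}\label{local}
Let $X$ be a rationally connected variety over $\CC(B)$. Any two points of $X(\CC(B))$ are $R$-equivalent over the completion of $\CC(B)$ at any point $b\in B$.
\end{prop}

We first show that this relation is preserved when sections degenerate. We then deduce from this property that it is trivial.

\subsection{A patching lemma}

We use the setting of field patching \cite{HHK} on the Berkovich line, as in \cite{Me}. Let $F$ be a complete nontrivially valued field of residue characteristic zero. Let $p\in F[u]$ be irreducible and let $\rho>0$ have no positive power in $|F^*|$. Put
$$V_1=\{|p|\geq\rho\},\qquad V_2=\{|p|\leq\rho\}$$
in $\PP^{1,an}_F$, and assume that $V_2$ is a disc over $F[u]/(p)$. Then $V_1\cap V_2$ is a point of type 3. Its ring of functions $F_0$ is a complete field in which $F(u)$ is dense. Put $A_i=\OO(V_i)$ and $F_i=\Frac A_i\subset F_0$. The fields $F_i$ are large, and $F_1\cap F_2=F(u)$.

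\begin{lem}\label{patch}
Let $X$ be rationally connected over $F$. Let $f_1\in X(F_1)$ and $f_2\in X(F_2)$ be $R$-equivalent over $F_0$. Then there is $f\in X(F(u))$ which is $R$-equivalent to $f_2$ over $F_2$ and has the same values as $f_1$ at finitely many given points of $V_1(F)$.
\end{lem}

\begin{proof}
Embed $X$ in a projective space. Take a standard affine chart containing $f_1$ and \'etale coordinates $\pi$ at $f_1$, both defined over $F$. Lemma \ref{ift} (ii) gives $0\neq h_1\in A_1$ and points $\Phi(a_1)\in X(F_1)$, for small $a_1\in A_1^n$, with
$$\pi\Phi(a_1)=\pi(f_1)+h_1a_1.$$
After multiplying $h_1$ by a function vanishing at the given points, $\Phi(a_1)$ and $f_1$ have the same values there.Rational functions are dense in the coset $\pi(f_1)+h_1A_1^n$, and $R$-equivalence over $F_0$ is open. Replacing $f_1$ by some $\Phi(a_1)$ and choosing $\Phi$ anew, we may thus assume that $f_1$ is algebraic over $F(u)$. By (a) and the density of $F_2$ in $F_0$, we then have $f_1\sim f_2$ over a finite extension $L\subset F_0$ of $F_2$. Enlarge $L$ so that it contains $\alpha=\sqrt{1+c/p}$, with $c\in F^*$ small. Note that $\alpha\notin F_2$.

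Lemma \ref{comb} gives $g$ over $F_2$ and $v\in L$ with $g(0)=f_2$ and $g(v)=f_1$. By Lemma \ref{ift} (ii), the smooth scheme of maps sending $0$ to $f_2$ has a local parametrization $a_2\mapsto g_{a_2}$ by small elements of $A_2^r$. Consider
$$\Psi(a_1,a_2,v')=\pi(g_{a_2}(v'))-\pi(f_1)-h_1a_1\in F_0^n,$$
for $v'\in F_0$ near $v$. This map of $F$-Banach spaces is given by convergent power series. The vanishing in Lemma \ref{comb} shows that the image of $\partial\Psi/\partial a_2$ at $(0,0,v)$ is an $A_2$-module which spans $L^n$ over $F_2$. It therefore contains $(hA_2+h\alpha A_2)^n$ for some $0\neq h\in A_2$. We claim that
$$h_1A_1+hA_2+h\alpha A_2=F_0.$$

For $\beta\in F_0^*$, the quotient $F_0/(h_1A_1+\beta A_2)$ is the $H^1$ of a line bundle on $\PP^1$. Let $\mathrm{Res}:F_0\,du\to H^1(\PP^1,\Omega^1)=F$ be the natural map. By Serre duality, the linear forms on this quotient are the maps $x\mapsto\mathrm{Res}(x\omega)$, with $h_1\omega$ regular on $V_1$ and $\beta\omega$ regular on $V_2$. Since $F_0$ is a field, the linear form on $F_0$ determines $\omega$. If the claim failed, there would be $\omega\neq0$ such that $h\omega$ and $h\alpha\omega$ both lie in $F_2\,du$. This contradicts $\alpha\notin F_2$.

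Thus $\partial\Psi/\partial(a_1,a_2)$ is surjective. By the open mapping theorem and successive approximation, $\Psi=0$ has a small solution for every $v'$ near $v$. Take $v'\in F(u)$. The points $\Phi(a_1)\in X(F_1)$ and $g_{a_2}(v')\in X(F_2)$ are close to $f_1$ in $X(F_0)$ and have the same image under $\pi$. Hence they are equal, and they define the required point $f$.
\end{proof}

\subsection{Specialization of sections}

Let $\kappa$ be algebraically closed and let $X$ be rationally connected over $K=\kappa((t))$. A point $\sigma\in X(\Frac\kappa[[s,t]])$ has a specialization $\spe\sigma\in X(K)$ at $s=0$. It is also a point over $\kappa((s))((t))$.

\begin{lem}\label{closed}
If $\sigma_1\sim\sigma_2$ over $C((t))$ for some extension $C$ of $\kappa((s))$, then $\spe\sigma_1\sim\spe\sigma_2$ over $K$.
\end{lem}

\begin{proof}
We may replace $s$ by any of its roots. For $r<1$, let $K_r$ be the completion of $K(s)$ for the Gauss norm with $|s|=r$. By (b), we may assume that $\sigma_1\sim\sigma_2$ over the henselian field of convergent Laurent series in $t$ over $\kappa((s))$. Finitely many such series lie in $\Frac\kappa[[s,t/s^e]]$ for some $e$. Hence $\sigma_1\sim\sigma_2$ over $K_r$ for $r$ close to $1$.

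Fix such an $r$, and fix $r'$ with $r<r'<1$, so that $|t|,r,r'$ are multiplicatively independent. The algebraic closure of $K_{r'}$ is generated by the roots of $s$ and $t$. Replacing $s$, $r$ and $r'$ by their $N$-th roots for a suitable $N$, we get
$$\sigma_i\sim\spe\sigma_i\quad\text{over }K_{r'}(t^{1/N}).$$

View $\sigma_i$ as a map from the open unit disc over $K$ to $X$. Put $F=K_r$, $p=1-tu^N$, $\rho=r/r'$ and $\phi=s/p$. On $V_2$ the function $tu^N$ is a principal unit, hence an $N$-th power, and $V_2$ is a disc over $F(t^{1/N})$. On $V_1$ we have $|\phi|\leq r'$, with equality at $V_1\cap V_2$. Thus $s\mapsto\phi$ extends to a $K$-embedding $K_{r'}(t^{1/N})\to F_0$.

Lemma \ref{patch} now applies to $f_1=\sigma_i\circ\phi$ and to the constant $f_2=\spe\sigma_i$. Since $\phi(0)=s$ and $\phi(\infty)=0$, it gives $\sigma_i\sim\spe\sigma_i$ over $K_r$. Therefore $\spe\sigma_1\sim\spe\sigma_2$ over $K_r$.

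Finally apply Lemma \ref{patch} with $F=K$, $p=u$, $\rho=r$ and $f_i=\spe\sigma_i$. We obtain $f$ with $f(\infty)=\spe\sigma_1$ and, by (c), $f(0)\sim\spe\sigma_2$.
\end{proof}

\subsection{Double covers of the line}

Let us prove Proposition \ref{local}. By Weil restriction we may assume $B=\PP^1$ and $b=0$. Fix a regular projective model $\XX$. In this subsection a \textit{section} is a point of $X(C(t))$, for some algebraically closed field $C\supset\CC$, and $\sim$ means $R$-equivalence over $C((t))$.

\begin{lem}\label{jets}
There is an integer $m$, independent of $C$, such that two sections congruent modulo $t^m$ are equivalent.
\end{lem}

\begin{proof}
Otherwise take inequivalent sections $x_i\equiv y_i$ modulo $t^i$, over fields $C_i$. Let $\OO^*$ be a nonprincipal ultraproduct of the rings $C_i[[t]]$. Then $\OO^*[1/t]$ is a henselian valuation ring containing $\CC(t)$, and the points $(x_i)$ and $(y_i)$ have the same reduction. The residue field is henselian for the $t$-adic valuation, hence large. By (a) and the smoothness of $ev$, the two points are joined by a very free curve over $\Frac\OO^*$. By \L o\'s's theorem $x_i\sim y_i$ for some $i$, a contradiction.
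\end{proof}

Call two sections \textit{conjugate} if they become equivalent after $\CC$-embeddings of their fields in a common algebraically closed field. This is an equivalence relation. Let $\delta(\sigma)$ be the least transcendence degree over $\CC$ of a field over which a conjugate of $\sigma$ is defined.

The scheme of sections with the same $m$-jet as $\sigma$ has a point over the algebraic closure of the field of definition of this jet. So $\delta$ is bounded, by Lemma \ref{jets}. Let $c$ be its maximum. Fix $y\in X(\CC(t))$ and a section $x$ over a field $C_0$ with $\delta(x)=c$. We will show that $x$ is conjugate to $y$. It then follows that $c=0$, so that $x$ can be any point of $X(\CC(t))$, and the proposition follows from (b).

We write $\kappa\{\!\{s\}\!\}$ for the field of Puiseux series. Any extension of it embeds over it in $\kappa'\{\!\{s\}\!\}$ for a large $\kappa'\supset\kappa$. Lemma \ref{closed} applies to sections over these fields.

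\medskip
\textit{Step 1: a family of conics.} For $(p,q)\in\Aff^2$ let $Q_{p,q}\to\PP^1$ be the double cover
$$w^2=t^2+2pt+q^2,$$
with the marked point $e=(0,q)$. If $p=\pm q$, it has a component $Q^+$ given by $w=t+p$. For $q\neq0$, the point $e$ lies on $Q^+$ when $p=q$, and on the other component when $p=-q$. These are the two degenerations compared in the WDVV relation.

Consider the $\CC$-scheme of triples $(p,q,f)$, where $q\neq 0$ and $f:Q_{p,q}\to\XX$ is a map over $\PP^1$ congruent to $y$ modulo $t^m$ at $e$. By Lemmas \ref{sec} and \ref{jets} we may assume $H^1(x^*\Theta)=0$. Over $C_0\{\!\{s\}\!\}$, take $(p,q)=(-s,s)$, so that the node lies above $t=s$. Put $x$ on $Q^+$. On the other component put a section $y'\equiv y$ modulo $t^m$, with $y'(s)=x(s)$ and $H^1(y'^*\Theta(-m[0]-[s]))=0$. Our scheme is smooth over $\Aff^2$ at this point.

Let $M$ be the closure of the corresponding component in the relative Hilbert scheme of $Q\times_{\PP^1}\XX$. It is integral, projective and dominant over $\Aff^2$, hence flat outside a finite set. By flattening, there is a composite $H\to\Aff^2$ of blow-ups of points such that the strict transform $\tilde M\to H$ is flat. The fibre $H_0$ over the origin is connected.

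Let $\mu$ be a geometric point of $\tilde M$ with $p=\pm q$. Its cycle has degree one over each component of the conic, so it defines a section $\sigma(\mu)$ over $Q^+\simeq\PP^1$. This construction commutes with specialization. Letting $s$ tend to $0$ above, we find a point $\mu_0$ lying over a closed point of $H_0$ with $\sigma(\mu_0)=x$.

\medskip
\textit{Step 2: moving along $H_0$.} Let $h_0,h_1$ be closed points of an irreducible curve $\Lambda\subset H_0$. Suppose that $\sigma(\mu_0)$ is conjugate to $x$ for some $\mu_0$ above $h_0$. We show that the same holds above $h_1$.

By flatness, $\mu_0$ is the specialization of a point $\mu$ over a field $C=\kappa\{\!\{s\}\!\}$ which lies above the generic point of $\Lambda$. After enlarging $\kappa$, we have $\sigma(\mu)\sim\sigma'$, where $\sigma'$ is defined over an algebraically closed subfield $C'\subset C$ of transcendence degree at most $c$. Lemma \ref{closed} gives $\sigma(\mu_0)\sim\spe\sigma'$. The residue field of $C'$ therefore has transcendence degree $c$, so that the valuation is trivial on $C'$.

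Consequently $\sigma'$ is conjugate to $x$. Moreover $C'$ and $\CC(\Lambda)$ are linearly disjoint over $\CC$, since the valuation is nontrivial on $\CC(\Lambda)$. We can thus choose another embedding $C\to\kappa'\{\!\{s\}\!\}$ which sends $C'$ into $\kappa'$ and induces on $\CC(\Lambda)$ a place centred at $h_1$. The new specialization $\mu_1$ of $\mu$ lies above $h_1$, and $\sigma(\mu_1)\sim\sigma'$ by Lemma \ref{closed}.

\medskip
\textit{Step 3: conclusion.} Let $h_1\in H_0$ lie on the strict transform of the line $p=q$. By Step 2 there is $\mu_1$ above $h_1$ with $\sigma(\mu_1)$ conjugate to $x$. By flatness, $\mu_1$ is the specialization of a point $\mu'$ with $p=q\neq0$. In turn, $\mu'$ is the specialization of a map $f$ congruent to $y$ modulo $t^m$ at $e$, and $t$ is a local coordinate at $e$ throughout this last degeneration.

The proof of Lemma \ref{jets} applies equally to formal sections, so the germ of $f$ at $e$ is equivalent to $y$. Since $e\in Q^+$ for $\mu'$, Lemma \ref{closed} gives $\sigma(\mu')\sim y$, and then $\sigma(\mu_1)\sim y$. Thus $x$ is conjugate to $y$. \qed

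\section{Sections with prescribed jets}\label{s4}

In this section $S\neq B$ is a connected compact domain with smooth boundary. We fix a rationally connected variety $X$ over $\CC(B)$ of dimension $n\geq3$, and a regular model $\XX\subset\PP^r\times B$.

\begin{prop}\label{global}
There are a section $x_0$, a finite set $\Sigma_1\subset S$ and an integer $m$ such that every $y\in X(K_S)$ which agrees with $x_0$ on $(m+1)\Sigma_1$ is $R$-equivalent to $x_0$ over $\MM(S)$.
\end{prop}

\subsection{Small deformations}

There is an irreducible component $\mathcal T$ of $U$, defined over $\CC(B)$, whose evaluation at one point is surjective onto $X$ with geometrically irreducible generic fibre (compare \cite{Ko03}). Indeed, fix a rational point. Over an algebraic closure, (\cite{TX}, Prop.~3.2) gives a component of very free curves based at this point whose endpoint evaluation has these two properties. Smoothing combs with one tooth from each conjugate component gives another such component (\cite{TX}, Lemma~3.1). It does not depend on the attaching points, so it is Galois invariant. We take for $\mathcal T$ the component of $U$ containing it. Its generic fibre is smooth and irreducible and contains a geometrically irreducible subvariety, so it is geometrically irreducible.

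Choose a finite set $\Sigma\subset B$, meeting $S$, outside which $\XX\to B$ is smooth and $\mathcal T$ extends to a family of very free curves, open in the relative Hom scheme, with surjective evaluation. Put $\Sigma_1=\Sigma\cap S$.

Apply Lemma \ref{spray} to the generic point of $\XX$ and spread out. We obtain a homogeneous form $h$ on $\XX$, with coefficients regular on an affine open subset $B^\circ\supset S$, such that the conclusion of that lemma holds over $\{h\neq0\}$. We may assume that the fibres of $\mathcal T$ over this open set are geometrically irreducible.

Now apply Lemma \ref{ift} over the affine variety
$$\Big\{(\xi,\eta)\ :\ [\xi]\in\XX_{B^\circ},\ \sum\xi_i\eta_i=1\Big\},$$
with $\sigma=[\xi]$ and with $Z$ the complement in $\XX$ of the hyperplane $\eta$. Let $N$ be the resulting exponent. Since rational points are Zariski dense (\cite{GHS}, \cite{KMM}), there is a section $x_0$ with $h(x_0)\neq0$. We choose
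$$m>N\,\mathrm{ord}_b\,h(x_0)\quad\text{for all } b\in\Sigma_1.$$

The next lemma is an analytic version of the argument of Moret-Bailly \cite{MB}.

\begin{lem}\label{skolem}
Let $W\to B$ be smooth and quasi-projective, with geometrically irreducible generic fibre. Let $\Xi\subset S$ be a finite subset of its image. Then $W$ has a point over a finite \'etale cover of the semi-local ring of $\OO(S)$ at $\Xi$.
\end{lem}

\begin{proof}
By Bertini's theorem we reduce to relative dimension one. Let $p:\bar W\to B$ be a smooth projective surface compactifying $W$. For $b\in\Xi$, choose a component $C_b$ of the fibre which meets $W$. By Zariski's lemma there is a line bundle $\mathcal A$ of large relative degree $d$ which has degree zero on all the other components of these fibres. Let $\Delta_b$ be the sum of $d$ disjoint local sections through $C_b\cap W$. The stalk of $R^1p_*\OO(\Delta_b)$ at $b$ is killed by some power $t^e$ of a local parameter.

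Near the fibre, $\mathcal A(-\Delta_b)$ is topologically trivial, so it is the exponential of a germ of $R^1p_*\OO$. Interpolate these germs to order $e+1$ on a Stein neighbourhood of $S$. Twisting $\mathcal A$, we obtain an analytic line bundle $\mathcal A'$ isomorphic to $\OO(\Delta_b)$ modulo $t^{e+1}$.

By Nakayama's lemma $t^e$ kills the stalk of $R^1p_*\mathcal A'$. Hence the section which defines $\Delta_b$ on the fibre lifts to a germ of $p_*\mathcal A'$. Interpolating again, we find a section of $\mathcal A'$ near $p^{-1}(S)$ whose divisor meets each fibre above $\Xi$ transversally in $d$ points of $W$. This divisor gives the cover.
\end{proof}

\begin{lem}\label{small}
Let $z_w$ be a holomorphic family of sections agreeing with $x_0$ on $m\Sigma_1$, with $z_0\in X(K_S)$. Then $z_w\sim z_0$ over $\MM(S)$ for all small $w$.
\end{lem}

\begin{proof}
Let $A$ be the ring of holomorphic germs along $S\times\{0\}$ and let $I=(w)$. This is a henselian pair. As $S$ is Stein and has the homotopy type of a graph, the point $z\in\XX(A)$ has unimodular homogeneous coordinates. So $h(z)\in A$ is defined up to a unit. Near $b\in\Sigma_1$ it is a unit times $t^{\mathrm{ord}_b h(x_0)}$. In particular $h(z_0)\neq 0$.

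Let $\Xi$ be the set of zeros of $h(z_0)$ in $S\setminus\Sigma_1$. The section $z_0$ is defined over a finite cover of $B$ to which a neighbourhood of $S$ lifts. On this cover, apply Lemma \ref{skolem} to the scheme of $n$-tuples of curves of $\mathcal T$ through $z_0$ with independent tangent vectors. Its fibres above $\Xi$ are nonempty, because the tangent vector of a very free curve can be varied freely. Thus the conclusion of Lemma \ref{spray} holds for $z_0$ over $\OO(S)[1/h']$, for some $h'$ with no zero on $\Xi$. Let $N'$ be the corresponding exponent in Lemma \ref{ift}.

Let $\ell\in\OO(S)$ be an equation of $\Sigma_1$. The ideal $(h(z)^N,h'^{N'})$ contains $\ell^m$ locally at every point of $S\times\{0\}$. By Cartan's Theorem B,
$$\ell^m=a\,h(z)^N+a'h'^{N'}\quad\text{with } a,a'\in A.$$
Choose holomorphic fibre coordinates along $z_0(S)$, centred at $z_0$. In these coordinates $z=\ell^m\zeta$, where $\zeta$ has entries in $I$. Put $z'=a'h'^{N'}\zeta$. Then $z'\equiv z_0$ modulo $h'^{N'}I$, and $z'\equiv z$ modulo $h(z)^NI$. Lemmas \ref{ift} (i) and \ref{spray} give $z_0\sim z'_w\sim z_w$ for small $w$.
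\end{proof}

It follows that the class in $X(\MM(S))/R$ is constant in a connected algebraic family of sections agreeing with $x_0$ on $m\Sigma_1$.

\subsection{Combs on double covers}

Let $y$ be as in Proposition \ref{global}. Replace $B$ by a finite cover over which $y$ is defined and to which a neighbourhood of $S$ lifts. Replace $\Sigma$ by its inverse image, and $\XX$ by a regular model unchanged near $S$ and outside $\Sigma$. This does not affect Lemma \ref{small}. Put $\Sigma_2=\Sigma\setminus\Sigma_1$.

A nonempty open subset of a compact connected group generates it in boundedly many steps. Hence every divisor class of large degree on $B$ contains a reduced effective divisor supported outside $S\cup\Sigma$. We can therefore choose a line bundle $\mathcal L$ of large degree with sections $P_0,P_2$ such that
$$\mathrm{div}\,P_0=\Sigma_1+A_0,\qquad \mathrm{div}\,P_2=\Sigma_2+A_2,$$
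where $A_0$ and $A_2$ are reduced and disjoint from $S\cup\Sigma$.

Let $H=H^0(B,\mathcal L^2)$. For $0\neq D\in H$, let $B_D\to B$ be the cover $w^2=D$. Let $H^\circ$ be the complement of the hyperplanes $D(b)=0$, $b\in\Sigma$. It is the product of a torus and an affine space. Let $H^{sm}\subset H^\circ$ be the locus where $B_D$ is smooth.

A \textit{lift} is a $B$-morphism $f$ from $B_D$ to the smooth locus of $\XX\to B$ which agrees with $x_0$ over $m\Sigma_1$. It is \textit{unobstructed} if $H^1(f^*\Theta(-m\Sigma_1))=0$. For $D\in H^{sm}$, a \textit{comb} is a curve in $B_D\times_B\XX$ formed by the graph of a lift, its handle, and by disjoint smooth free rational curves in fibres not above $\Sigma$, each meeting the handle. It is \textit{unobstructed} if its normal bundle, twisted by $-m\Sigma_1$, has no $H^1$. This holds if the handle is unobstructed.

Unobstructed combs form a scheme $\mathcal N$, smooth over $H^{sm}$. On a geometric fibre $\mathcal N_D$, let $\approx$ be the equivalence relation which identifies two points of one connected component, and identifies a comb with its handle when the handle is unobstructed.

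\begin{lem}\label{invariant}
Let $D\in H^{sm}(\CC)$, and fix a holomorphic section of $B_D\to B$ near $S$. The class in $X(\MM(S))/R$ of the restriction of the handle to this sheet depends only on the $\approx$-class of the comb.
\end{lem}

\begin{proof}
Consider a component of $\mathcal N_D$. On a dense open subset the handles form an algebraic family, and the class is constant there by Lemma \ref{small}. Take any comb in the component. Its teeth are free, so each moves in an irreducible family dominating the handle. Keeping the handle fixed, we can therefore deform the comb inside $\mathcal N_D$ until no tooth lies above $S$. The nearby combs then restrict to a holomorphic family near $S$, and Lemma \ref{small} applies again.
\end{proof}

Let $M$ be an irreducible component of the scheme of unobstructed lifts, which is smooth over $H\setminus\{0\}$. The Galois group of $\CC(H)$ acts on the $\approx$-classes of the geometric generic fibre of $\mathcal N$. The classes which meet $M$ form one finite orbit. Let $H'\to H$ be the corresponding finite normal cover, and let $\mathcal N'$ be the union of the components of $\mathcal N$ which meet these classes.

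By normality we have morphisms $\rho:\mathcal N'\to H'$ and $\rho:M\to H'$. A comb whose handle lies in $M$ has the same image as its handle. Indeed, this holds over the generic point of $H$, and such combs form a scheme smooth over $H$.

\begin{lem}\label{etale}
The cover $H'\to H$ is \'etale over $H^\circ$.
\end{lem}

In the proof we keep a degeneration fixed near $\Sigma$ and deform it elsewhere. This is a form of the local-global principle for deformations used in \cite{XX}, where related unpublished work of Starr and Tian is also reported.

\begin{proof}
By purity it suffices to exclude ramification along a divisor $E'$ whose image $E$ meets $H^\circ$. Let $o$ be a general point of $E'$, with image $D_0$. Near $o$, the equation of $E$ is a unit times an $e$-th power, where $e$ is the ramification index. The curve $B_{D_0}$ is smooth unless $E$ is the discriminant, in which case it has one node.

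Choose $\gamma\in M(\CC((s)))$ lying above $H^{sm}$ such that $\rho(\gamma)$ tends to $o$. After base change, take its stable limit and contract the trees above $\Sigma$. We get a family of nodal curves over $\CC[[s]]$, with special fibre $C_0\to B_{D_0}$. On it, $\gamma$ is a morphism except possibly at the points of $C_0$ above $\Sigma$.

Let $V_0$ be the formal versal deformation space of the pair $(D_0,\,C_0\to B_{D_0})$. It is regular, and the pull-back of $E$ is reduced. Indeed, if $B_{D_0}$ is smooth then $V_0\to H$ is formally smooth. Otherwise the equation of $E$ becomes the product of the smoothing parameters of the chain of nodes which joins the two branches of the node of $B_{D_0}$. Let $V$ be the completed product of $V_0$ and $\Spec\CC[[s]]$, and let $\mathcal C\to V$ be the universal curve. Our family defines an arc in $V$.

\medskip
\textit{Modifying the target.} Let $c\in C_0$ lie above $\Sigma$. The complete local ring of $\mathcal C$ at $c$ is $\OO(V)[[t]]$, where $t$ is a parameter on $B$. Take general affine coordinates $(z,y)$ on $\PP^r$, where $z$ consists of $n$ coordinates. They are then \'etale at the generic point of the limit section near $c$. There is a Weierstrass polynomial $g\in\CC[[s]][t]$, divisible by $t$, such that the coordinates $(z_\gamma,y_\gamma)$ of $\gamma$ lie in $\CC[[s,t]][1/g]$ and $z$ is \'etale along $\gamma$ over this ring. For large $k\geq m$ put
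$$z=z_\gamma+g^{2k+2}a,\qquad y=y_\gamma+g^{k+1}\tau .$$

This change of coordinates modifies the bundle $\PP^r\times\mathcal C$ along the relative divisor $g=0$. Do this for every $c$, and let $\mathcal Z\to\mathcal C$ be the strict transform of $\XX\times_B\mathcal C$ in the new projective bundle. Along our arc, $\gamma$ is now a section of $\mathcal Z$, given near $c$ by $a=\tau=0$. By the normal form (\ref{normal}), $\mathcal Z\to\mathcal C$ is smooth along this section. Over $s\neq0$, any deformation of it defines a morphism to $\XX$ near $g=0$, with the same $m$-jets as $\gamma$ above $\Sigma$.

\medskip
\textit{Deforming the limit.} Attach many general free rational curves, in the fibres of $\mathcal Z\to\mathcal C$, to each component of the graph of $C_0$. As in (\cite{GHS}, \S2), the normal bundle of the resulting curve has no $H^1$. Let $W$ be the spectrum of the complete local ring of the relative Hilbert scheme at this curve. It is formally smooth over $V$. So $W$ is regular, and the pull-back of $E$ to $W$ is reduced.

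The teeth extend along the arc, since they are free. This gives an arc in $W$ whose generic point is a comb $\gamma^+$ with handle $\gamma$. A neighbourhood of $\gamma^+$ in $W$ maps to $\mathcal N'$, hence to $H'$, and this map extends to $W$ by normality. As $\rho(\gamma^+)=\rho(\gamma)$, it sends the closed point to $o$. The equation of $E$ is thus a unit times an $e$-th power on $W$. Therefore $e=1$.
\end{proof}

\subsection{Exchanging the sheets}

We now prove Proposition \ref{global}. By Lemmas \ref{sec} and \ref{small} we can replace $x_0$ and $y$ by sections $x$ and $y$, in the same classes over $\MM(S)$ and with the same jets on $(m+1)\Sigma_1$, such that $y=x$ on $A_0$ and
$$H^1(x^*\Theta(-m\Sigma_1))=0,\qquad H^1(y^*\Theta(-m\Sigma_1-\mathrm{div}\,P_0))=0.$$

Consider the pairs $(P,y')$, where $0\neq P\in H^0(B,\mathcal L)$ and $y'$ is a section which agrees with $x$ on $m\Sigma_1+\mathrm{div}\,P$ and satisfies the analogous vanishing. They form a scheme smooth over $H^0(B,\mathcal L)$. For each pair, placing $x$ on the sheet $w=P$ and $y'$ on the sheet $w=-P$ gives an unobstructed lift $(x,y')$ on $B_{P^2}$. Take the component of pairs through $(P_0,y)$, and let $M$ be the component of unobstructed lifts to which it maps.

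By Lemma \ref{etale}, the field $\CC(H')$ is generated by roots of monomials in the functions $D(b)$, $b\in\Sigma$. Since $M\to H$ is smooth at $(x,y)$, the cover $H'\to H$ has a holomorphic section near $P_0^2$. The functions $D(b)$ with $b\in\Sigma_1$ all vanish at this point, so they occur with integral exponents. Hence $H'$ is dominated by a cover obtained by extracting roots of the $D(b)$, $b\in\Sigma_2$. This cover is totally ramified at $P_2^2$. Consequently, a small ball $\Omega$ around $P_2^2$ has connected inverse image in $H'$, and this remains true after removing any proper algebraic subset.

For $D\in\Omega$, the cover $B_D$ splits near $S$ into two sheets, close to $w=P_2$ and $w=-P_2$. For a lift $f$, let $r_+(f)$ and $r_-(f)$ in $X(\MM(S))/R$ be the classes of its two restrictions. By Lemma \ref{small} they are locally constant on the part of $M$ above $\Omega$.

Our component of pairs dominates $H^0(B,\mathcal L)$, so it contains a pair $(P_1,y')$ with $P_1$ close to $P_2$. By Lemma \ref{small}, $y'\sim y$ over $\MM(S)$. Choose $f\in M$ close to $(x,y')$ and lying above a general $D\in\Omega$. Then
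$$r_+(f)=[x],\qquad r_-(f)=[y].$$
The group $\mathbb G_m$ acts on lifts through $(D,w)\mapsto(\lambda^2D,\lambda w)$. Being connected, it preserves $M$. Taking $\lambda=-1$, we find that $f\circ\iota\in M$, where $\iota$ is the involution of $B_D$.

There is a dense Zariski open subset of $H^{sm}$ over which $H'$ is a covering, $M$ is a topological fibration, and two points of a fibre of $M$ with the same image under $\rho$ are $\approx$-equivalent. For the last property one spreads out finitely many equivalences between components of the geometric generic fibre. We may assume that $D$ lies in this subset.

Above the intersection of this subset with $\Omega$, join $\rho(f)$ to $\rho(f\circ\iota)$ by a path in $H'$. Lift it to a path in $M$ from $f$ to some $f_1$. Then $r_+(f_1)=r_+(f)$ and $f_1\approx f\circ\iota$. By Lemma \ref{invariant},
$$[x]=r_+(f)=r_+(f_1)=r_+(f\circ\iota)=r_-(f)=[y].$$
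This proves the proposition. \qed

\section{Proof of the theorem}\label{s5}

By \cite{GHS} we have $X(K_S)\neq\emptyset$. By Lemma \ref{nash} it suffices to show that two given points of $X(K_S)$ are $R$-equivalent over $\MM(S)$.

The variety and the two points are defined over the function field of a finite cover of $B$ to which a neighbourhood of $S$ lifts. We replace $B$ by this cover, and $S$ by a larger connected compact domain with smooth boundary, still different from $B$. Replacing $X$ by $X\times\PP^3$, we are in the situation of section \ref{s4}. Let $x_0$, $\Sigma_1$ and $m$ be given by Proposition \ref{global}. It is enough to show that every $x\in X(\CC(B))$ is $R$-equivalent to $x_0$ over $\MM(S)$.

For $b\in\Sigma_1$, let $\hat K_b\supset K_S$ be the completion of $\CC(B)$ at $b$. By Proposition \ref{local}, $x\sim x_0$ over $\hat K_b$. By (b) this already holds over the henselization, hence over a finite extension $L_b\subset\hat K_b$ of $K_S$.

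Apply Lemma \ref{comb} to the large field $K_S$ and to $L=\prod_bL_b$. We obtain $g:\PP^1_{K_S}\to X$ and elements $v_b\in L_b$ with
$$g(0)=x,\qquad g(v_b)=x_0.$$
By weak approximation on the line, choose $v\in\CC(B)$ so close to each $v_b$ that $y=g(v)$ agrees with $x_0$ on $(m+1)\Sigma_1$. Then $x\sim y$ over $K_S$, and $y\sim x_0$ over $\MM(S)$ by Proposition \ref{global}. \qed

\section{Proof of the corollary}\label{s6}

Cut two copies of $B$ along $\Gamma$ and glue them crosswise. This gives a double cover $\tilde B\to B$ branched at the endpoints of $\Gamma$. The closure $S$ of one copy of $B\setminus\Gamma$ is a connected compact subset of $\tilde B$, different from $\tilde B$.

By Theorem \ref{main}, the two given points are $R$-equivalent over $K_S$. Since this field is large, they lie on a single rational curve by (a). Its coefficients generate a finite extension of $\CC(B)$ inside $\MM(S)$, and restriction embeds $\MM(S)$ in the field of meromorphic functions on $B\setminus\Gamma$.

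Finally, a smooth complete intersection with $\sum d_i\leq n$ is a Fano variety, hence is rationally connected by the theorem of Campana and Koll\'ar--Miyaoka--Mori (\cite{Ko96}, V.2). \qed

\end{document}
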